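# Solvability of the ring/black hole boundary value problem for the stationary axisymmetric Einstein equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** A uniformly rotating ring of dust around a black hole is described by a boundary value problem for the Ernst equation with a Dirichlet condition on the ring, a mixed Neumann/Dirichlet condition in the gap, and two unknown rims. We prove that this problem has a solution for every size and angular momentum of a nondegenerate horizon, every rest mass and redshift of the ring, and both senses of rotation. No parameter is assumed to be small. The spacetimes are asymptotically flat and regular on the axis and the horizon, and the dust forms a single ring of positive density. The proof treats the problem as a thin obstacle problem and rests on a monotonicity property of the light cones.

## 1. Introduction

In the 1990s, Neugebauer and Meinel [22] found the exact field of the uniformly rotating disk of dust, which Bardeen and Wagoner [2] had computed numerically two decades earlier. This disk and the Kerr black hole are the basic equilibrium configurations obtained from boundary value problems (BVPs) for the Ernst equation [21]. It is natural to ask for a configuration containing both a black hole and uniformly rotating, self-gravitating dust.

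Lenells and Fokas [16] recovered the Neugebauer–Meinel disk by the unified transform, and Lenells [15] then constructed disk/black hole solutions in terms of genus four theta functions. Those disks extend to the horizon, whereas physical dust must form a ring separated from the horizon by a gap. Lenells and Pei [17] singled out this ring/black hole BVP as an outstanding problem, and solved a Neumann problem for a disk as a step towards it.

Related configurations have been studied by other methods. There are exact static superpositions of black holes with disks made of counter-rotating streams [13, 14], and stationary ones with an infinite annular disk [12]. Light rotating rings and disks have been treated in linear perturbation theory [8, 26], and fluid rings numerically [1]. Jabiri [11], building on [7], proved that Kerr black holes can be surrounded by a sufficiently small amount of Vlasov matter. We know of no earlier existence proof for the ring/black hole BVP, even for a ring of small mass.

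In this paper we prove that the BVP is solvable on the whole range of its natural parameters. The size and angular momentum of a nondegenerate horizon and the rest mass and redshift of the ring can be prescribed independently. In particular, the ring may be arbitrarily heavy and arbitrarily relativistic. Our result is an existence theorem: we obtain neither a closed formula nor uniqueness.

The approach has three steps. First, we replace the conditions at the two rims by a one-sided constraint on the corotating Ernst potential. This gives a thin obstacle problem, which we penalize. Second, we show that along a continuum of penalized solutions issuing from the Schwarzschild metric, the light cones open up with increasing distance from the equatorial plane. This monotonicity confines the matter and yields a priori estimates. Third, we remove the penalty, and use the monotonicity again to show that the matter forms one ring.

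We use the harmonic map formulation of Weinstein [25] and the identity of Mazur [20]. The equations (2.9) for the light cones are a form of the Ernst equation used by Chandrasekhar [5]. Propagating a sign along a continuum of solutions goes back to Rabinowitz [24], and the maximum principle in small domains to [3]. Penalization and tangential difference quotients are standard for the scalar thin obstacle problem [23]. At the axis we lift to higher dimensions, as in [7, 9].

### 1.1. Organization of the paper

Section 2 formulates the BVP and Section 3 states the results. The penalized problem is introduced in Section 4. Section 5 proves the monotonicity and Section 6 the a priori estimates. In Section 7 we remove the penalty and identify the ring. Section 8 treats the axis, the horizon and infinity, and completes the proofs.

## 2. Preliminaries

### 2.1. The Ernst equation

We use geometric units and Weyl coordinates, in which

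$$g=-N^2dt^2+X(d\varphi-\omega\,dt)^2+e^{2\mu}(d\rho^2+d\zeta^2),\qquad N^2X=\rho^2. \tag{2.1}$$

Let $G$ be the $(t,\varphi)$-part of $g$. Functions of $(\rho,\zeta)$ are viewed as axisymmetric functions on Euclidean $\mathbb R^3$, with Laplacian $\Delta$ and $r^2=\rho^2+\zeta^2$. The vacuum equations for $G$ are

$$\Delta\log X=-|S|^2,\qquad \operatorname{div}(X^2\rho^{-2}\nabla\omega)=0,\qquad S:=\frac X\rho\nabla\omega. \tag{2.2}$$

Define the twist potential $Y$ by

$$Y_\rho=X^2\omega_\zeta/\rho,\qquad Y_\zeta=-X^2\omega_\rho/\rho. \tag{2.3}$$

Then $|S|=|\nabla Y|/X$ and $\operatorname{div}(X^{-2}\nabla Y)=0$, so $(X,Y)$ is a harmonic map into the hyperbolic half-plane. For any two such maps, the function

$$\Psi=\frac{(X-X')^2+(Y-Y')^2}{XX'} \tag{2.4}$$

is subharmonic [20, 25]. The remaining vacuum equations determine $\mu$ by quadrature. If $\partial$ is the complex derivative in any conformal coordinate on the $(\rho,\zeta)$-plane, they read

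$$\partial\big(\mu+\tfrac12\log X\big)=\frac{\rho}{4\,\partial\rho}\,\frac{(\partial X)^2+(\partial Y)^2}{X^2}. \tag{2.5}$$

In terms of $G$, the $\zeta$-component is $\mu_\zeta=\frac\rho4\operatorname{tr}(G^{-1}G_\rho G^{-1}G_\zeta)$.

Given an angular velocity $\Omega$, let $\xi=\partial_t+\Omega\partial_\varphi$ and

$$v=\frac X\rho(\Omega-\omega),\qquad W=-g(\xi,\xi)=N^2(1-v^2),\qquad a=-\frac{\rho v}{W}. \tag{2.6}$$

Thus $X=\rho^2/W-Wa^2$ and $\omega=\Omega+Wa/X$. The corotating Ernst potential is $f_\Omega=W+ib$, where

$$b_\zeta=W^2a_\rho/\rho,\qquad b_\rho=-W^2a_\zeta/\rho. \tag{2.7}$$

These expressions are regular at $W=0$, and $f_\Omega$ solves the Ernst equation $(\operatorname{Re}f)\Delta f=\nabla f\cdot\nabla f$ [21]. Where $W>0$, the pair $(W,b)$ is another harmonic map into the hyperbolic half-plane. With $U=\frac12\log W$, its equations are

$$\Delta U=-\frac{|\nabla b|^2}{2W^2},\qquad \operatorname{div}(W^{-2}\nabla b)=0. \tag{2.8}$$

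### 2.2. The light cones

The null directions of $G$ have angular velocities $p=\omega+\rho/X$ and $q=\omega-\rho/X$. The system (2.2) is equivalent to

$$\Delta p=\frac{2|\nabla p|^2}{p-q},\qquad \Delta q=-\frac{2|\nabla q|^2}{p-q}. \tag{2.9}$$

We have $W>0$ if and only if $q<\Omega<p$, and in that case

$$\frac1{p-\Omega}+\frac1{\Omega-q}=\frac{2\rho}W,\qquad \frac1{\Omega-q}-\frac1{p-\Omega}=2a. \tag{2.10}$$

The vertical opening of the cones is measured by $\alpha=p_\zeta/(p-q)$ and $\beta=-q_\zeta/(p-q)$, which satisfy

$$\alpha+\beta=-X_\zeta/X,\qquad \alpha-\beta=Y_\rho/X. \tag{2.11}$$

Differentiating (2.10) gives, where $W>0$,

$$U_\zeta=\frac12\Big(\frac{1+v}{1-v}\,\alpha+\frac{1-v}{1+v}\,\beta\Big),\qquad a_\zeta=\frac X\rho\Big(\frac\alpha{(1-v)^2}-\frac\beta{(1+v)^2}\Big). \tag{2.12}$$

**Lemma 2.1.** *Let $s\in\mathbb R$. At a point with $\rho>0$, the following conditions are equivalent, (iv) being included if $W>0$:*

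1. *(i)* $-X_\zeta/X=\frac12sN^2(1+v^2)$ *and* $Y_\rho=-s\rho^2v$;
2. *(ii)* $\alpha=\frac14sN^2(1-v)^2$ *and* $\beta=\frac14sN^2(1+v)^2$;
3. *(iii)* $G_\zeta=-s\,(\xi^\flat\otimes\xi^\flat+\frac12WG)$;
4. *(iv)* $U_\zeta=\frac14sW$ *and* $a_\zeta=0$.

*Proof.* By (2.11) and (2.12), conditions (i), (ii) and (iv) are equivalent. Both sides of (iii) are trace-free, so it suffices to compare them on the two null directions of $G$. For $\ell=\partial_t+p\,\partial_\varphi$ we have $G_\zeta(\ell,\ell)=-4N^2\alpha$ and $G(\xi,\ell)=-N^2(1-v)$. The formulas for $q$ are analogous. ∎

### 2.3. The boundary value problem

Let $k>0$ and let the horizon occupy $\{\rho=0,\ |\zeta|\le k\}$. Define $\eta\ge0$, $\theta\in[0,\pi]$ and $R$ by

$$\zeta+i\rho=k\cosh(\eta+i\theta),\qquad R=k(1+\cosh\eta).$$

The Schwarzschild metric has $X=X_0:=R^2\sin^2\theta$. Writing $X=X_0e^u$, we put (2.1) in the form

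$$g=-e^{-u}\Big(1-\frac{2k}R\Big)dt^2+e^uR^2\sin^2\theta\,(d\varphi-\omega\,dt)^2+e^{2\lambda-u}R^2(d\eta^2+d\theta^2). \tag{2.13}$$

We call $g$ a *ring/black hole spacetime* if there are radii $0<\rho_1<\rho_2<\infty$ and constants $\Omega\neq0$, $c>0$ such that the following hold, with $\mathcal R=\{\rho_1\le\rho\le\rho_2,\ \zeta=0\}$.

- **(a) Vacuum and symmetry.** The functions $u,\omega,\lambda$ are even in $\zeta$. They are smooth in $(R,\cos\theta)\in[2k,\infty)\times[-1,1]$ outside $\mathcal R$, and $C^1$ up to $\mathcal R$ from either side. The metric is Ricci flat outside $\mathcal R$.
- **(b) Regular axis.** We have $\lambda=u$ on $\{\rho=0,\ |\zeta|\ge k\}$.
- **(c) Regular horizon.** On $R=2k$, $\lambda$ is constant and $\omega$ equals a constant $\Omega_h$.
- **(d) Asymptotic flatness.** We have $u,\lambda=O(r^{-1})$ and $\omega=O(r^{-3})$, and each derivative gains a factor $r^{-1}$.
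- **(e) Uniformly rotating dust.** We have $W=c$ on $\mathcal R$, and the surface stress tensor is $\sigma c^{-1}\xi^\flat\otimes\xi^\flat$. The density $\sigma$ is continuous, positive for $\rho_1<\rho<\rho_2$, and zero at both rims.

Condition (b) excludes conical singularities. By (c), the metric extends smoothly in Kruskal coordinates to a bifurcate Killing horizon, whose surface gravity times area equals $4\pi k$. The Komar angular momentum of this horizon is $J=\frac18(Y(0,k)-Y(0,-k))$. The dust has four-velocity $c^{-1/2}\xi$, redshift $c^{-1/2}-1$, and rest mass

$$M_0=\frac{2\pi}{\sqrt c}\int_{\rho_1}^{\rho_2}\sigma e^\mu\rho\,d\rho. \tag{2.14}$$

For the Ernst potential, the conditions on the plane $\zeta=+0$ become

$$f_\Omega=c\ \text{ on }\mathcal R,\qquad \partial_\zeta\operatorname{Re}f_\Omega=0\ \text{ and }\ \operatorname{Im}f_\Omega=0\ \text{ elsewhere}. \tag{2.15}$$

This is the mixed problem proposed in [17].

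## 3. Main results

**Theorem 3.1 (Rings of arbitrary mass and redshift).** *Let $k>0$, $J\in\mathbb R$, $0<c<1$ and $M_0>0$. There is a ring/black hole spacetime with these parameters and $\Omega>0$, and there is one with $\Omega<0$. Each satisfies (2.15), has $W<c$ on the equatorial plane outside the ring, and obeys*

$$2k\sqrt c\le\rho_1<\rho_2\le\frac{\sqrt{1-c}}{|\Omega|},\qquad N^2+\rho|\omega|\le1. \tag{3.1}$$

The angular velocity can be prescribed instead of the mass. Each pair $(k,J)$ determines one subextremal Kerr metric, whose mass $M$ satisfies $M^2-J^2/M^2=k^2$. We mark its quantities with a subscript $K$.

**Theorem 3.2 (Rings of prescribed angular velocity).** *Let $k>0$, $J\in\mathbb R$ and $\Omega\ne0$, and suppose that $0<c<\sup_\rho W_K(\rho,0)$. Then there is a ring/black hole spacetime with parameters $(k,J,\Omega,c)$. It has the further properties listed in Theorem 3.1.*

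**Remark 3.3 (The range of parameters).** The range in Theorem 3.1 cannot be enlarged. In any ring/black hole spacetime $u$ is superharmonic and tends to zero, so $u\ge0$ and $c\le N^2<1$ on the ring.

**Remark 3.4 (Circular orbits).** Consider any timelike circular equatorial geodesic of a subextremal Kerr metric, prograde or retrograde, stable or not. Theorem 3.2 gives a ring with the same angular velocity for every redshift larger than that of the geodesic.

The reflection $\varphi\mapsto-\varphi$ reverses the signs of $J$ and $\Omega$. We therefore assume $\Omega>0$ from now on.

## 4. The penalized problem

We work in $\mathbb R^3_+=\{\zeta>0\}$ and call its boundary *the plane*. We shall solve the boundary condition of Lemma 2.1 on the plane together with

$$W\le c,\qquad s\ge0,\qquad s\,(W-c)=0.$$

The ring will be the contact set $\{W=c\}$.

### 4.1. The linear problem

Let $A=\{\rho=0,\ \zeta\ge k\}$, $d(x)=\operatorname{dist}(x,A)$ and $r_\pm^2=\rho^2+(\zeta\mp k)^2$. Since $X_0=(r_+-\zeta+k)(r_-+\zeta+k)$, the function $\log X_0$ is harmonic off $A$, and

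$$|\nabla\log X_0|\le\frac Cd,\qquad -\partial_\zeta\log X_0=\frac1{r_+}-\frac1{r_-}\ge0. \tag{4.1}$$

Moreover $X_0\ge\rho^2$ everywhere, $X_0\ge4k^2$ on the plane, and $X_0\le Cd$ on bounded sets.

Fix a compact interval $I\subset(0,\infty)$, viewed also as an annulus in the plane. Let $\mathcal N$ be a small neighborhood of this annulus. Let $B_x$ be the part of the ball $B(x,\vartheta d(x))$ in the closed half-space, with $\vartheta<1/4$ so small that $B_x$ misses $I$ whenever $x\notin\mathcal N$. Put

$$[u]=\sup|u|+\sup_xd(x)^{1/3}[u]_{C^{1/3}(B_x)}.$$

Let $\mathfrak B$ be the Banach space of triples $z=(F,m,j)$, where $F$ is axisymmetric with $(1+r)^4F\in L^4(\mathbb R^3_+)$, and $m,j\in C(I)$ are extended by zero. Given $z$, extend $F$ evenly and set

$$u(x)=\frac1{4\pi}\int_{\mathbb R^3}\frac{|F(x')|\,dx'}{|x-x'|}+\frac1{2\pi}\int_{\zeta'=0}\frac{|m(x')|\,dx'}{|x-x'|},\qquad X=X_0e^u. \tag{4.2}$$

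Then $u\ge0$, $-\Delta u=|F|$, and $-u_\zeta=|m|$ on the plane. Standard potential estimates bound $[u]$, $(1+r)u$ and, outside $\mathcal N$, $(1+r)^2|\nabla u|$ by $C\|z\|$. Note that $N^2\le1$.

**Lemma 4.1.** *Let $y(\rho)=\int_0^\rho j$. The equation $\operatorname{div}(X^{-2}\nabla Y)=0$ has an energy-minimizing solution with $Y=4J$ on $A$ and $Y=y$ on the plane. It satisfies $\|S\|_2\le C(|J|+\|j\|_\infty)$ and*

$$|Y|\le Y_*:=\max(4|J|,\sup|y|),\qquad |Y-4J|\le C(k)\,Y_*X^2. \tag{4.3}$$

*The function $\omega$ in (2.3) can be normalized to vanish at infinity, and is constant on the horizon. With constants depending only on $k$, $I$, $\mathcal N$ and bounds for $[u]$, $Y_*$, $\|S\|_2$, we have*

$$|\nabla Y|\le CX^2/d,\qquad |S|+|\omega|\le C(1+r)^{-3}\quad\text{outside }\mathcal N, \tag{4.4}$$

$$\|\nabla Y\|_{L^\ell(\mathcal N)}\le C_\ell\,(1+\|j\|_\infty)\quad\text{for all }\ell<\infty. \tag{4.5}$$

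*Proof.* Take a smooth $\psi$ with $0\le\psi\le1$, equal to $0$ near $0$ and to $1$ on $[\frac12,1]$. Put

$$Y_0=4J\psi(\cos\theta)+(1-\psi(\cos\theta))\,y(\rho).$$

Where $Y_0\ne4J$, we have $X_0\ge\frac34R^2$ and $|\nabla Y_0|\le C(|J|+\|j\|_\infty)/R$. Let $Y$ minimize $\int X^{-2}|\nabla Y|^2$ in $Y_0+H$, where $H$ is the completion of $C_c^\infty(\mathbb R^3_+\setminus A)$ in this norm. Comparison with $Y_0$ bounds $\|S\|_2$.

The minimizer is the limit of the solutions with boundary values $Y_0$ on an exhaustion of $\mathbb R^3_+\setminus A$. The function $X^2$ is a supersolution, because

$$\operatorname{div}(X^{-2}\nabla X^2)=2\Delta\log X\le0.$$

Since $|Y_0|\le Y_*$ and $|Y_0-4J|\le C(k)Y_*X^2$, the maximum principle gives (4.3).

Where $y$ is constant, we may reflect $Y-y$ oddly and $X$ evenly. The Schauder gradient estimate on $B_x$ then gives the first bound in (4.4). On bounded sets outside $\mathcal N$, it follows that $|S|\le CX/d\le C$ and $|\nabla\omega|\le C\rho/d\le C$. In particular, $\omega$ is Lipschitz there and constant on the horizon. The bound (4.5) is the Calderón–Zygmund estimate for continuous coefficients and Lipschitz boundary values.

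For large $r$, reflect $\omega$ evenly and regard $\rho$ as the radial variable of $\mathbb R^4$. Then $\operatorname{div}(N^{-4}\nabla\omega)=0$ outside a ball in $\mathbb R^5$. This equation is uniformly elliptic, and the Dirichlet integral of $\omega$ is at most $C\|S\|_2^2$. The axis has zero capacity, so the equation holds across it.

By the Sobolev inequality we can normalize $\omega$ so that its $L^{10/3}$ norm there is at most $C$. Local boundedness estimates show that $\omega\to0$ and that $|\omega|\le C$ on a fixed large sphere. The Green function of a uniformly elliptic divergence form operator on $\mathbb R^5$ is comparable to $r^{-3}$ [19], so $|\omega|\le Cr^{-3}$. Finally, the gradient estimate on $B_x$ gives $|\nabla\omega|\le Cr^{-3}/\rho$, that is, $|S|\le Cr^{-3}$. ∎

### 4.2. The fixed point equation

Fix $k$, $J$ and $c\in(0,1)$. Choose $0<\Omega_0<\Omega_1$ with $2k\sqrt c\,\Omega_1>\sqrt{1-c}$, and set

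$$I_0=\big[\,2k\sqrt c,\ \sqrt{1-c}/\Omega_0\,\big].$$

Choose $I$ and a smooth function $0\le\chi\le1$, supported in the interior of $I$, with $\chi=1$ on $I_0$.

Let $0<\varepsilon\le1$, $\tau\in[0,1]$ and $\Omega\in[\Omega_0,\Omega_1]$. For $z\in\mathfrak B$, define $X$ by (4.2). Define $Y$ and $\omega$ by Lemma 4.1, with $(J,j)$ replaced by $(\tau J,\tau j)$. On the plane put $s_0=\varepsilon^{-1}\chi\,(W-c)^+$, and let

$$T_{\tau,\Omega}(z)=\Big(|S|^2,\ \ \tfrac12\tau^2s_0N^2(1+v^2),\ \ -\tau s_0\rho^2v\Big). \tag{4.6}$$

The map $T$ is continuous and compact in $(\tau,\Omega,z)$. To see this, consider a bounded set of $z$. By (4.5), the last two components of $T$ are bounded in $C^{1/3}(I)$. The first is precompact for locally uniform convergence in $\mathbb R^3_+\setminus A$, by Schauder estimates. It is also bounded in $L^5(\mathcal N)$, and by $C(1+r)^{-6}$ outside $\mathcal N$. This gives compactness in $\mathfrak B$. Continuity follows because the minimizer $Y$ depends continuously on $X$ and $Y_0$ in the energy norm. Note also that $T_{0,\Omega}\equiv0$.

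We call a fixed point of $T$ a *penalized solution*, and put $s=\tau^2s_0$ and $\Sigma=\operatorname{supp}s$. For such a solution, $(X,Y)$ is a smooth harmonic map in $\mathbb R^3_+\setminus A$. By Schauder theory it is $C^{1,1/3}$ up to the plane, where it satisfies Lemma 2.1(i). Outside $\Sigma$ it extends smoothly across the plane by reflection. In particular, $S$ and $\nabla u$ are bounded and tend to zero at infinity.

## 5. Monotonicity of the light cones

Call a penalized solution *monotone* if $\alpha,\beta\ge0$ for all $\rho,\zeta>0$. By (4.1), the Schwarzschild solution $z=0$ at $\tau=0$ is monotone.

**Proposition 5.1.** *For fixed $\varepsilon$, the monotone solutions form an open and closed subset of the set of all penalized solutions $(\tau,\Omega,z)$.*

*Proof.* Convergence of penalized solutions in $\mathfrak B$ implies convergence of $|S|$ in $L^3$. It also implies locally uniform convergence of $\alpha,\beta$ in $\{\rho,\zeta>0\}$. Hence the subset is closed.

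Put $D=p-q$, $P=\nabla p/D$ and $Q=\nabla q/D$. Then $S=P+Q$, $\nabla D=D(P-Q)$ and $\Delta D=2D(|P|^2+|Q|^2)$. Differentiating (2.9) in $\zeta$ and inserting $p_\zeta=D\alpha$, $q_\zeta=-D\beta$, we find

$$\begin{aligned}\Delta\alpha-2S\cdot\nabla\alpha+2|S|^2\alpha&=2|P|^2(\alpha-\beta),\\ \Delta\beta+2S\cdot\nabla\beta+2|S|^2\beta&=2|Q|^2(\beta-\alpha).\end{aligned} \tag{5.1}$$

By (2.11), the function $n=\max(-\alpha,-\beta)$ satisfies

$$2n\le|S|+|\nabla u|-(r_+^{-1}-r_-^{-1}). \tag{5.2}$$

Thus $\alpha$ and $\beta$ are positive near the pole $r_+=0$. For a monotone solution, (5.1) and the strong maximum principle therefore give $\alpha,\beta>0$ throughout $\{\rho,\zeta>0\}$.

Next we show that there is an absolute constant $\nu_0>0$ such that a penalized solution is monotone whenever

$$\nu:=\|S\|_{L^3(\{n>0\})}<\nu_0.$$

The right-hand sides of (5.1) have the favorable sign for the smaller of $\alpha,\beta$. Hence Kato's inequality gives

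$$\Delta n\ge-2|S||\nabla n|-2|S|^2n^+$$

in the sense of distributions in $\{\rho,\zeta>0\}$. By (5.2), $n^+$ is bounded and tends to zero at infinity. By Lemma 2.1(ii), $n\le0$ on the plane.

For $\delta>0$, let $n_\delta=(n-\delta)^+$. We test the inequality with $\phi^2n_\delta$, where $\phi$ runs through cutoffs that vanish near the line $\rho=0$, tend to $1$ elsewhere, and have $\int|\nabla\phi|^2\to0$ on bounded sets. Since $S$ and $n_\delta$ are bounded, we obtain $\nabla n_\delta\in L^2$ and

$$\int|\nabla n_\delta|^2\le2\int|S|\,n_\delta|\nabla n_\delta|+2\int|S|^2n_\delta(n_\delta+\delta).$$

By the Hölder and Sobolev inequalities, the right-hand side is at most

$$C(\nu+\nu^2)\|\nabla n_\delta\|_2^2+C\delta\|S\|_{12/5}^2\|\nabla n_\delta\|_2.$$

For small $\nu$, this gives $\|n_\delta\|_6=O(\delta)$. Hence $n\le0$, as claimed.

Finally, consider penalized solutions converging to a monotone one. The limit has $\alpha,\beta>0$, so the sets $\{n>0\}$ eventually avoid every compact subset of $\{\rho,\zeta>0\}$. Since $|S|$ converges in $L^3$, we get $\nu\to0$. The subset is therefore open. ∎

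**Lemma 5.2.** *A monotone solution satisfies*

$$X_\zeta\le0,\qquad N^2+\rho|\omega|\le1. \tag{5.3}$$

*At every point of the plane where $W\ge c$,*

$$2k\sqrt c\le\rho\le\sqrt{1-c}/\Omega. \tag{5.4}$$

*In particular $s=\tau^2\varepsilon^{-1}(W-c)^+$. Moreover,*

$$\|S\|_2^2\le C(k,J)\Big(1+\int s\rho\,d\rho\Big). \tag{5.5}$$

*Proof.* The first inequality follows from (2.11). As $\zeta\to\infty$, we have $p\to1/\rho$ and $q\to-1/\rho$. By monotonicity, $p\le1/\rho$ and $q\ge-1/\rho$, which is the second inequality. Inserting these bounds in (2.10) gives $W\le1-\Omega^2\rho^2$ wherever $W>0$. On the plane we also have $W\le N^2\le\rho^2/(4k^2)$. This proves (5.4).

Both $\omega$ and $Y$ are locally Lipschitz in the closed quadrant. By (2.3), (4.4) and Stokes' theorem,

$$\frac1{2\pi}\|S\|_2^2=\iint(\omega_\zeta Y_\rho-\omega_\rho Y_\zeta)\,d\rho\,d\zeta=4\tau J\Omega_h+\int s\rho^2v\,\omega\,d\rho.$$

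The last integral is at most $\int s\rho\,d\rho$, since $\rho|\omega|\le1$ and $|v|<1$ on $\Sigma$. For $0<\zeta<k/2$ we have $X\ge3k^2$, and hence

$$|\Omega_h|\le|\omega(k,\zeta)|+\frac1{3k^2}\int_0^k|S|\rho\,d\rho.$$

Averaging over $\zeta$ gives $|\Omega_h|\le1/k+C\|S\|_2$, and (5.5) follows. ∎

## 6. A priori estimates

In this section all solutions are monotone. Constants are independent of $\varepsilon$, $\tau$ and $\Omega\in[\Omega_0,\Omega_1]$.

### 6.1. Bounds for the metric

**Lemma 6.1.** *The quantities $\int s\,d\rho$, $\sup|Y|$, $\|S\|_2$, $\sup u$ and $\|\nabla u\|_2$ are bounded.*

*Proof.* On $\Sigma$ we have $N^2\ge W\ge c$. Hence $u\le\log(1/c)$ and $m\ge cs/2$ there. Evaluating (4.2) at a point of $\Sigma$ bounds $\int m\,d\rho$, and therefore $\int s\,d\rho$. Since $|Y_\rho|\le s\rho^2$ on the plane, (4.3) bounds $Y$, and (5.5) bounds $\|S\|_2$.

Because $X_\zeta\le0$, we have

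$$\rho^2\le X\le\rho^2/c\quad\text{for }\rho\in\Sigma,\ \zeta\ge0. \tag{6.1}$$

It remains to bound $u$ above the components of the complement of $\Sigma$.

Above the innermost component, let $\Psi$ be the function (2.4) formed with the Kerr map $(X_K,Y_K)$ for the parameters $(k,\tau J)$. The explicit Kerr formulas show that $\log(X_K/X_0)$ is bounded and tends to zero at infinity. They also give $|Y_K-4\tau J|\le C\sin^4\theta$, and show that $X_K$ is even and $Y_K$ is odd in $\zeta$.

Thus $\Psi$ extends evenly to a subharmonic function on a solid cylinder. The axis is removable, because $\Psi$ is bounded near it by (4.3). At infinity $\Psi\to0$. Indeed, for $\rho\le\zeta$ we obtain $(Y-4\tau J)/X\to0$ by integrating $|Y_\rho|\le CXr^{-3}$ from the axis, and for $\rho\ge\zeta$ we use $X\to\infty$. On the side of the cylinder, $\Psi\le C$ by (6.1). Hence $\Psi\le C$, and so $u\le C$, throughout the cylinder.

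If $\Sigma$ is empty, the cylinder is all of space, and the same argument gives

$$(X,Y)=(X_K,Y_K). \tag{6.2}$$

On any other component, $Y$ has a constant value $y_1$. We form $\Psi$ with the harmonic map $(\rho^2,y_1)$. Again $\Psi$ extends evenly and is subharmonic. It is bounded by $C$ on the sides and at infinity, by (6.1) and because $\rho\ge2k\sqrt c$. So $u\le C$ here too.

Finally, $\|\nabla u\|_2^2=\int|S|^2u+\int_{\zeta=0}mu\le C$. ∎

### 6.2. Estimates near the ring

Let $D_\delta$ denote a half-disk of radius $\delta$ in the $(\rho,\zeta)$-quadrant, centered at a point of $I_0$. We take $\delta<k\sqrt c$.

**Lemma 6.2.** *There are $\delta,c'>0$ such that $W\ge c'$ in every $D_\delta$ centered on $\Sigma$. Moreover, in any $D_\delta$ in which $W$ has a positive lower bound, $W$, $u$, $\omega$ are bounded in $C^{1/3}(D_{\delta/2})$ and $a$, $b$ in $C^{1,1/3}(D_{\delta/2})$. Here $b$ is normalized to vanish on the plane, and the bounds depend on $\delta$ and on the lower bound.*

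*Proof.* By (2.10), both $p-\Omega$ and $\Omega-q$ are at least $2c_1$ on $\Sigma$, where $c_1=c/(4\max I)$. By Lemma 6.1, $p$ and $q$ have bounded Dirichlet integrals near $I$. The Courant–Lebesgue lemma therefore gives a fixed $\delta>0$ with the following property. About each point of $\Sigma$ there is a semicircle, of radius between $\delta$ and $\sqrt\delta$, on which $p$ and $q$ oscillate by at most $c_1$.

In the enclosed half-disk, $p$ solves $\Delta p=2P\cdot\nabla p$. On the diameter $p_\zeta\ge0$, with equality outside $\Sigma$. By Hopf's lemma, the maximum of $p$ is attained on the semicircle, so $p-\Omega\ge c_1$ on the semicircle. By the same lemma, the minimum is attained on the semicircle or on $\Sigma$. Thus $p-\Omega\ge c_1$ in the half-disk. Likewise $\Omega-q\ge c_1$, and (2.10) gives $W\ge\rho c_1$.

Now suppose that $W\ge c'$ in $D_\delta$. Then $(W,b)$ is a harmonic map with bounded energy there. By Lemma 2.1(iv), on the diameter we have

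$$b=0,\qquad U_\zeta=\frac{\tau^2}{4\varepsilon}W(W-c)^+. \tag{6.3}$$

The last expression is a nondecreasing function of $U$.

Form (2.4) with $(W,b)$ and its translate $(W^h,b^h)$ by a small horizontal vector $h\in\mathbb R^3$. On the plane,

$$\Psi_\zeta=4\sinh(2U-2U^h)\,(U_\zeta-U^h_\zeta)\ge0.$$

So the even extension of $\Psi$ is subharmonic. The mean value inequality gives $\Psi\le C|h|^2$ in a smaller region. Therefore $|\partial_\rho f_\Omega|\le C$ in $D_{3\delta/4}$.

Averaging over a $\rho$-interval of length $l$ and using the energy bound, we get

$$|f_\Omega(\rho,\zeta)-f_\Omega(\rho,\zeta')|\le Cl+C\sqrt{|\zeta-\zeta'|/l}.$$

The choice $l=|\zeta-\zeta'|^{1/3}$ bounds $f_\Omega$ in $C^{1/3}$. Schauder theory for the second equation in (2.8) now bounds $b$ in $C^{1,1/3}$, and (2.7) does the same for $a$. The formulas following (2.6) give the bounds for $u$ and $\omega$. ∎

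**Proposition 6.3.** *The norm $[u]$ and the constants in (4.4) are bounded independently of $\varepsilon$. For each fixed $\varepsilon$, the monotone solutions form a bounded subset of $\mathfrak B$.*

*Proof.* Near $\Sigma$, the Hölder bound for $u$ follows from Lemma 6.2. Away from $\Sigma$ we use Cheng's estimate [6]: if a harmonic map sends a Euclidean ball of radius $l$ into a hyperbolic ball of radius $L$, then its gradient at the center is at most $C(L)/l$.

We apply this, after reflection, on balls which miss $\Sigma$ and have radius comparable to $d(x)$. On such a ball, $\log X$ has bounded oscillation by (4.1) and Lemma 6.1. Also $|Y-4\tau J|\le C\min(1,X^2)\le CX$ by (4.3). So the image has bounded diameter, and $|\nabla u|\le C/d$. Thus $[u]\le C$, and Lemma 4.1 gives (4.4) uniformly.

For fixed $\varepsilon$, the functions $m$ and $j$ are bounded because $s_0\le1/\varepsilon$, and $|v|<1$ where $s_0>0$. Then (4.4) and (4.5) bound $F=|S|^2$. ∎

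### 6.3. Slowly rotating rings are heavy

**Lemma 6.4.** *For every $B>0$ there is $\Omega_0>0$, depending only on $k,J,c,B$, such that every monotone solution with $(\tau,\Omega)=(1,\Omega_0)$ has $\int s\rho\,d\rho>B$.*

*Proof.* Suppose that $\int s\rho\,d\rho\le B$. Consider the annulus $\{L<\rho<2L\}$ in the plane. The average of $|x-x'|^{-1}$ over this annulus is at most $C/L$, uniformly in $x'$. Since $m\le s$, (4.2) and (5.5) show that the average of $u$ is at most $C(k,J)(1+B)/L$.

Choose $\delta>0$ with $1-\delta-4\delta^2/(1-\delta)\ge(1+c)/2$. For large $L$, we have $N^2\ge1-\delta$ on at least half of the annulus. Take $\Omega_0=\delta/(2L)$. On that half, (5.3) gives $\rho|\Omega-\omega|\le2\delta$, and so

$$W=N^2-\rho^2(\Omega-\omega)^2/N^2\ge(1+c)/2.$$

As $\varepsilon\le1$, it follows that $\int s\rho\,d\rho\ge\frac38(1-c)L^2$. This exceeds $B$ for large $L$, a contradiction. ∎

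## 7. The ring

### 7.1. Continuation

We use the Leray–Schauder theorem in the following form [18, 24]. Let $T:[0,1]\times\mathfrak B\to\mathfrak B$ be continuous and compact, with $T(0,\cdot)=0$. Then the connected component of $(0,0)$ in the set of fixed points is unbounded or meets $\{1\}\times\mathfrak B$.

Let $(\tau,\Omega)$ run along the polygonal path from $(0,\Omega_1)$ through $(1,\Omega_1)$ to $(1,\Omega_0)$. By Proposition 5.1, the component of the Schwarzschild solution consists of monotone solutions. By Proposition 6.3 it is bounded. It therefore reaches $(\tau,\Omega)=(1,\Omega_0)$.

For Theorem 3.2, we take $\Omega_0$ to be the given angular velocity, and select a solution at this endpoint for each $\varepsilon$.

For Theorem 3.1, we take $\Omega_0$ from Lemma 6.4 with $B=4M_0/\sqrt c$. By (5.4), $s=0$ on the part of the component where $\Omega=\Omega_1$. By connectedness, for each $\varepsilon$ there is a monotone solution with $\tau=1$, $\Omega\in[\Omega_0,\Omega_1]$ and

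$$\frac{\sqrt c}4\int s\rho\,d\rho=M_0. \tag{7.1}$$

### 7.2. Removal of the penalty

Let $\varepsilon\to0$, and mark the selected solutions with a subscript $\varepsilon$. By Section 6, along a subsequence $\Omega_\varepsilon\to\Omega$, and $u_\varepsilon$, $\omega_\varepsilon$ converge locally uniformly in the closed half-space. Since $\int(W_\varepsilon-c)^+d\rho\le C\varepsilon$, the limit has $W\le c$ on the plane. The contact set

$$\mathcal C=\{\rho:W(\rho,0)=c\}$$

is compact.

Near a point of the plane outside $\mathcal C$, we have $s_\varepsilon=0$ for small $\varepsilon$. Cheng's estimate and Schauder theory thus give smooth convergence of $(X_\varepsilon,Y_\varepsilon)$ away from $A\cup\mathcal C$. The limit solves (2.2) and is smooth across the plane outside $\mathcal C$. It satisfies $\alpha,\beta\ge0$ as well as (4.3), (4.4), (5.3) and (5.4). The uniform bounds on the sources in (4.2) also show that $(1+r)u$ and, outside $\mathcal N$, $(1+r)^2|\nabla u|$ are bounded.

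In a fixed neighborhood of $\mathcal C$ we have $W_\varepsilon\ge c/2$, so Lemma 6.2 applies. Hence $a_\varepsilon$ and $b_\varepsilon$ converge in $C^1$ to functions in $C^{1,1/3}$, and $U_\varepsilon\to U$ uniformly and weakly in $H^1$. By the weak form of (2.8), the nonnegative measures $\partial_\zeta U_\varepsilon$ on the plane converge weakly to $U_\zeta$, which is supported in $\mathcal C$. Thus $\Delta U\in C^{1/3}$, and on the plane

$$U\le\tfrac12\log c,\qquad U_\zeta\ge0,\qquad \big(U-\tfrac12\log c\big)U_\zeta=0.$$

Subtract from $U$ an even $C^{2,1/3}$ function with the same Laplacian. The result is a harmonic solution of the Signorini problem with a $C^2$ obstacle. By Caffarelli's theorem [4], such a solution is $C^{1,\gamma}$ up to the plane for some $\gamma>0$. Consequently $U$, $X$, $\omega$ and $Y$ are $C^{1,\gamma}$ up to the plane near $\mathcal C$.

Define $s=4U_\zeta/W$ on $\mathcal C$, and $s=0$ elsewhere. Then $s$ is continuous and nonnegative, and the conditions of Lemma 2.1 hold on the whole plane.

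We claim that $s\not\equiv0$. In the case of Theorem 3.1, this holds because (7.1) passes to the limit. In the case of Theorem 3.2, $s\equiv0$ would give the Kerr map, by the argument leading to (6.2). Then $W_K\le c$ on the plane, contrary to the hypothesis.

### 7.3. The shape of the ring

**Proposition 7.1.** *The set $\mathcal C$ is an interval $[\rho_1,\rho_2]$ with $\rho_1<\rho_2$. The function $s$ is positive on $(\rho_1,\rho_2)$ and vanishes at the endpoints.*

*Proof.* Suppose that $W<c$ on an interval $(\rho',\rho'')$ with endpoints in $\mathcal C$. There $p$ is smooth and even in $\zeta$, with $p_\zeta\ge0$ above the plane. Hence $p_{\zeta\zeta}\ge0$ on the interval, and (2.9) gives

$$p_{\rho\rho}+\Big(\frac1\rho-\frac{2p_\rho}{p-q}\Big)p_\rho\le0.$$

At both endpoints $p>\Omega$, so $p>\Omega$ in between by the minimum principle. Similarly $q<\Omega$. Thus $W>0$ on the interval.

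By (2.12), $U_\zeta\ge0$ just above the interval, so $U_{\zeta\zeta}\ge0$ on it. Then (2.8) gives $(\rho U_\rho)_\rho\le0$. This forces $W\ge c$ on the interval, a contradiction. So $\mathcal C$ is an interval. Since $s$ is continuous and not identically zero, $\rho_1<\rho_2$ and $s(\rho_1)=s(\rho_2)=0$.

On $(\rho_1,\rho_2)$, the harmonic map $(W,b)$ has constant boundary values, so it is smooth up to the plane. As in Proposition 5.1, (5.1) and (5.2) give $\alpha,\beta>0$ for $\rho,\zeta>0$.

Suppose that $s$ vanishes at a point of $(\rho_1,\rho_2)$. Then $\alpha=\beta=0$ there, and Hopf's lemma gives $\alpha_\zeta,\beta_\zeta>0$. By (2.12), $U_{\zeta\zeta}>0$. But $U$ is constant along the ring, so $U_{\zeta\zeta}=\Delta U\le0$. This contradiction completes the proof. ∎

### 7.4. The stress tensor

Define $\mu$ in the quadrant by (2.5), and extend the metric evenly in $\zeta$. It is Ricci flat outside the ring and $C^1$ up to the ring from either side. By Lemma 2.1(iii) and $\det G=-\rho^2$, on the upper side of the plane we have

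$$\mu_\zeta=-\frac{\rho s}4\Big(\frac W\rho-W_\rho\Big)=-\frac{cs}4.$$

Here we used that $W=c$ and $W_\rho=0$ wherever $s\ne0$. The induced metric $h=G+e^{2\mu}d\rho^2$ therefore satisfies

$$h_\zeta=-s\big(\xi^\flat\otimes\xi^\flat+\tfrac c2h\big).$$

The second fundamental form $\mathcal K=\frac12e^{-\mu}h_\zeta$ changes sign across the plane. Israel's junction condition [10] gives the surface stress tensor

$$-\frac1{4\pi}\big(\mathcal K-(\operatorname{tr}\mathcal K)h\big)=\frac{e^{-\mu}s}{8\pi}\,\xi^\flat\otimes\xi^\flat.$$

This is dust of density $\sigma=ce^{-\mu}s/(8\pi)$. No additional source is concentrated on the rims, because the metric is Lipschitz and the rims have codimension two.

Proposition 7.1 now gives condition (e). The rest mass (2.14) equals $\frac{\sqrt c}4\int s\rho\,d\rho$, which in the case of Theorem 3.1 is the prescribed value. Since $W^2a_\zeta=0$ on the plane, (2.15) holds as well.

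## 8. Solution near the rotation axis and the horizon

It remains to verify (a)–(d) at $\rho=0$ and at infinity. Near the open horizon rod, $(X,Y)$ is a smooth harmonic map on $\mathbb R^3$. So we first consider $\theta<\pi/3$ and bounded $\eta$.

### 8.1. The functions $u$ and $Y$

On axisymmetric functions, $k^2(\cosh^2\eta-\cos^2\theta)\Delta=L_1$, where

$$L_i=\partial_\eta^2+\coth\eta\,\partial_\eta+\partial_\theta^2+i\cot\theta\,\partial_\theta.$$

The operator $L_i$ is the Laplacian of $\mathbb H^2\times\mathbb S^{i+1}$ acting on rotation invariant functions. Such a function is $C^{n,\gamma}$ on either of these manifolds exactly when it is $C^{n,\gamma}$ as an even function of $\eta$ and $\theta$.

Put $\hat u=u+2\log R$ and $Y=4J+Z\sin^4\theta$. By (4.3), $Z$ is bounded. With gradients taken in $(\eta,\theta)$, the equations become

$$L_1u=-e^{-2\hat u}\big(Z_\eta^2\sin^4\theta+(Z_\theta\sin\theta+4Z\cos\theta)^2\sin^2\theta\big), \tag{8.1}$$

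$$L_5Z=2\nabla\hat u\cdot\nabla Z+(4+8\hat u_\theta\cot\theta)Z. \tag{8.2}$$

The sets $\eta=0$ and $\theta=0$ have zero capacity in the lifted manifolds, so they are removable for bounded solutions.

The right-hand side of (8.1) is bounded, by (4.4). Hence $u\in C^{1,\gamma}$ for all $\gamma<1$. Then $\hat u_\theta\cot\theta=O(\theta^{\gamma-1})$ lies in every $L^\ell$ with $\ell<\infty$, and (8.2) gives $Z\in C^{1,\gamma}$.

Suppose now that $u,Z\in C^{n+1,\gamma}$. Then (8.1) gives $u\in C^{n+2,\gamma}$. Hence $\hat u_\theta\cot\theta\in C^{n,\gamma}$, and (8.2) gives $Z\in C^{n+2,\gamma}$. By induction, $u$ and $Z$ are smooth and even in $\eta$ and $\theta$. They are therefore smooth functions of $(R,\cos\theta)$, including at the pole.

### 8.2. The functions $\omega$ and $\lambda$

Up to a common sign, (2.3) reads

$$\omega_\eta=ke^{-2\hat u}\sinh\eta\,(Z_\theta\sin\theta+4Z\cos\theta),\qquad \omega_\theta=-ke^{-2\hat u}\sinh\eta\,\sin\theta\,Z_\eta.$$

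So $\omega$ is also smooth and even in $\eta$ and $\theta$. The same holds along the rest of the horizon, directly from (2.3). We already know that $\omega$ is constant on the horizon.

Subtracting the Schwarzschild version of (2.5), with $\partial=\partial_w$ and $w=\eta+i\theta$, we obtain

$$\partial\lambda=\frac{i\sinh\eta\,\sin\theta}{2\sinh w}\Big(2\,\partial\log X_0\,\partial u+(\partial u)^2+\frac{(\partial Y)^2}{X^2}\Big). \tag{8.3}$$

For $w\ne0$, the right-hand side is smooth up to $\eta=0$ and $\theta=0$, and $\lambda$ extends evenly across both. On $\theta=0$ it equals $\partial u$, and on $\eta=0$ it vanishes. Thus $\lambda$ is constant on the horizon, and we can fix the constant of integration so that $\lambda=u$ on the axis.

Near $w=0$, (8.3) is bounded, and

$$\lambda_{\eta\eta}+\lambda_{\theta\theta}=-\tfrac14\big(2\nabla\log X_0\cdot\nabla u+|\nabla u|^2+X^{-2}|\nabla Y|^2\big).$$

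The right-hand side is smooth and even. The isolated point $w=0$ is therefore removable, and $\lambda$ is smooth at the pole. This proves (a), (b) and (c). Since $Y=4J$ on $A$ and $Y$ is odd in $\zeta$ near the horizon, the horizon has angular momentum $J$.

### 8.3. Infinity

We already have $u=O(r^{-1})$, $\nabla u=O(r^{-2})$ and $\omega=O(r^{-3})$. For large $r$, the equations are

$$\Delta u=-\rho^2N^{-4}|\nabla\omega|^2\ \text{ in }\mathbb R^3,\qquad \operatorname{div}(N^{-4}\nabla\omega)=0\ \text{ in }\mathbb R^5.$$

Applying Schauder estimates alternately to these two equations on rescaled dyadic annuli gives the decay of all derivatives of $u$ and $\omega$. Then (8.3) gives $\nabla\lambda=O(r^{-2})$, with corresponding bounds for higher derivatives. Since $\lambda=u$ on the axis, $\lambda=O(r^{-1})$. This proves (d).

The bounds (3.1) are (5.3) and (5.4), and $W<c$ on the plane outside the ring by the definition of $\mathcal C$. This completes the proofs of Theorems 3.1 and 3.2. ∎
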